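\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{paralist}
\usepackage{xcolor}
\usepackage{framed}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=violet]{hyperref}
\colorlet{shadecolor}{blue!05}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\EX}{\mathbf{E}}
\newcommand{\conv}{\mathsf{conv}}
\newcommand{\aff}{\mathsf{aff}}
\newcommand{\vol}{\mathsf{vol}}
\newcommand{\el}{\mathsf{ell}}
\newcommand{\core}{\mathsf{core}}
\newcommand{\Shrink}{\textbf{Shrink}}
\newcommand{\Sweep}{\textbf{Sweep}}
\newcommand{\Search}{\textbf{Search}}
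\newcommand{\Inspect}{\textbf{Inspect}}

\begin{document}
\title{Property Testing with Second Derivatives: \\ Polylogarithmic Testers for Convexity on Hypergrids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A property of functions $f:[n]^d\to\R$ that is defined by bounds on first derivatives can be tested with $O(\eps^{-1}d\log n)$ queries. Much less is known for the basic second-order property, convexity. It has a logarithmic tester on the line, but for $d\ge2$ every non-adaptive tester needs polynomially many queries. The adaptive complexity has been open even for the square $[n]^2$.

We show that in every fixed dimension, convexity has an adaptive one-sided tester that makes $O(\eps^{-1}\log^{d+1}n)$ queries. The tester remains polylogarithmic under log-concave distributions and under product distributions with unimodal marginals.

The tester replaces the binary search tree of the one-dimensional algorithms by a search graph of ellipsoids, which minimizes $f$ minus any linear function in $O(\log n)$ steps. Our main technical result is a local certification rule for the nodes of this graph. For convex $f$, every node that the search needs is certified. For arbitrary $f$, a typical point lies in only polylogarithmically many nodes that can be reached through certified ones.
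\end{abstract}

\section{Introduction}

A property tester has query access to a function, and must tell whether the function has a property or differs from all functions with the property on an $\eps$-fraction of the domain. Some of the most studied properties of real-valued functions on the hypergrid $[n]^d$ are conditions on derivatives. First derivatives are well understood. Chakrabarty, Dixit, Jha and Seshadhri~\cite{CDJS14} gave optimal testers for monotonicity, the Lipschitz property and all other \emph{bounded derivative properties}, under any product distribution. Their tester picks a random axis-parallel line and follows a binary search tree on it. A dimension reduction theorem shows that such lines see a fair share of the distance.

The natural next case is a bound on the second derivative, that is, convexity. Here dimension reduction fails completely. The function $f(x_1,x_2)=x_1x_2$ is linear on every axis-parallel line, yet a convex function can agree with it on at most two points of each antidiagonal. Worse, the violations to convexity can be confined to one of polynomially many directions, and the direction can change from place to place and from scale to scale. A tester has to discover this geometry from the function itself. In this paper we show that it can do so with polylogarithmically many queries.

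\paragraph{Previous Work.}
Parnas, Ron and Rubinfeld~\cite{PRR03} gave an $O(\eps^{-1}\log n)$-query convexity tester for the line $[n]$, and raised the problem of higher dimensions. Ben-Eliezer~\cite{Ben19} improved the bound for the line to $O(\eps^{-1}\log(\eps n))$. Blais, Raskhodnikova and Yaroslavtsev~\cite{BRY14} proved an $\Omega(\log n)$ lower bound for non-adaptive testers.

The work closest to ours is that of Belovs, Blais and Bommireddi~\cite{BBB20}. They proved that $\Omega(\eps^{-1}\log(\eps n))$ queries are needed on the line even with adaptivity. For $[n]^d$ with $d\ge2$ and constant $\eps$, they proved that non-adaptive testers need $\Omega((n/d)^{d/2})$ queries. On the stripe $[3]\times[n]$ they gave an adaptive $O(\log^2n)$-query tester, although non-adaptive testers need $\Omega(\sqrt n)$ queries there. They left open whether adaptivity gives a polylogarithmic tester on $[n]^2$. We know of no earlier tester that makes $o(n^d)$ queries on $[n]^d$ for any $d\ge2$.

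\subsection{Convex Functions on the Hypergrid}

We write $[n]=\{1,\ldots,n\}$ and assume $n\ge2$. The dimension $d$ is fixed, and the constants in $O(\cdot)$ may depend on $d$ and on nothing else.

\begin{definition}\label{def:convex}
A function $f$ is \emph{convex on} a finite set $S\subseteq\R^d$ if it agrees on $S$ with some convex function $\R^d\to\R$. A function $f:[n]^d\to\R$ is \emph{convex} if it is convex on $[n]^d$.
\end{definition}

For a \emph{slope} $p\in\R^d$, let $g_p(y):=f(y)-\langle p,y\rangle$. Convex functions have subgradients, and a maximum of affine functions is convex. Hence
\begin{equation}\label{eq:support}
\text{$f$ is convex on $S$}\iff\text{every $x\in S$ minimizes $g_p$ over $S$ for some slope $p$.}
\end{equation}

\begin{definition}\label{def:tester}
Let $\cD$ be a distribution on $[n]^d$. A function $f$ is \emph{$\eps$-far} from convex if $\Pr_{x\sim\cD}[f(x)\ne h(x)]\ge\eps$ for all convex $h$. A \emph{one-sided tester} for convexity w.r.t.\ $\cD$ knows $\cD$ and $\eps$, and may query $f$ adaptively. It always accepts a convex function, and it rejects an $\eps$-far function with probability at least $2/3$.
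\end{definition}

\subsection{Main Results}

\begin{theorem}\label{thm:main}{\bf [Main upper bound]}
Convexity of functions $f:[n]^d\to\R$ has a one-sided tester w.r.t.\ the uniform distribution that makes $O(\eps^{-1}\log^{d+1}n)$ queries.
\end{theorem}

This answers the question of~\cite{BBB20}, in every fixed dimension. Together with their non-adaptive lower bound, it shows that adaptivity gives an exponential saving for all $d\ge2$. For first derivatives the optimal testers are non-adaptive~\cite{CDJS14}.

By testing $\pm(f-q)$ for a known function $q$, the theorem covers any one-sided bound on the second derivative. For example, $q(x)=\frac12x^{\top}Ax$ gives the restrictions to $[n]^d$ of functions with $\nabla^2f\succeq A$, or with $\nabla^2f\preceq A$. This includes strong convexity.

The tester extends to many non-uniform distributions. Call a set $P\subseteq[n]^d$ \emph{lattice-convex} if $P=\conv(P)\cap\Z^d$.

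\begin{definition}\label{def:tame}
A distribution $\cD$ is \emph{$(m,\eps)$-tame} if there are lattice-convex sets $P_1,\ldots,P_m$ with the following property. Outside a set of mass at most $\eps/2$, every point $y$ lies in some $P_i$ with $\cD(y)\le m/|P_i|$.
\end{definition}

\begin{theorem}\label{thm:tame}
Convexity has a one-sided tester w.r.t.\ any $(m,\eps)$-tame distribution that makes $O(\eps^{-1}(m\log n)^{d+1})$ queries.
\end{theorem}

\begin{corollary}\label{cor:dist}
Convexity can be tested with $\eps^{-1}(k\log(n/\eps))^{O(1)}$ queries w.r.t.\ any product distribution whose marginals have at most $k$ modes. It can be tested with $\eps^{-1}(\log(n/\eps))^{O(1)}$ queries w.r.t.\ any distribution whose mass function is the restriction of a log-concave function. The exponents depend only on $d$.
\end{corollary}

We do not settle the exact complexity. The $\Omega(\log n)$ lower bound of~\cite{BBB20} extends to $[n]^d$ by ignoring all coordinates but one, so the right exponent of $\log n$ lies between $1$ and $d+1$. We do not handle arbitrary product distributions. Our bounds count queries only, and we make no claim about running time.

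\subsection{Technical highlights}

{\bf From search trees to search graphs.} The soundness proof of the search tree testers~\cite{EKK+00,CDJS14} shows that any two points that pass their own checks are consistent with each other, because both were compared with a common ancestor. We follow the same plan, with~\eqref{eq:support} as the notion of consistency.

For each slope $p$ we define a deterministic search for the minimum of $g_p$. It maintains an ellipsoid, reads $O(1)$ points near it, and moves to an ellipsoid of half the volume. When the ellipsoid becomes thin with respect to the lattice, the search cuts it into $O(1)$ hyperplane slices and continues in each. The ellipsoids are rounded to a fixed family, so the searches for all slopes live in one graph.

A point $y$ checks that it is consistent with the points read at every node that contains it. If it passes, then no search can wrongly discard it. A point $x$ looks for a slope $p$ whose search finds nothing below $g_p(x)$. If both succeed, then $g_p(y)\ge g_p(x)$.

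\smallskip\noindent
{\bf Certifying the nodes.} The difficulty is that the ellipsoids have polynomially many shapes and overlap heavily, so $y$ cannot visit all nodes that contain it. Suppose $f$ is convex, and a sublevel set of $g_p$ contains a point $z$ deep in its interior. Then this set has roughly the shape of a sublevel set of the symmetrized function $u\mapsto f(z+u)+f(z-u)$. The latter sets do not depend on $p$, and they are nested. So $z$ lies deep inside only $O(1)$ useful ellipsoids of each volume.

For non-convex $f$ this can fail, so we turn it into a rule. Every point $z$ computes its own list of $O(\log n)$ shapes, by running the search on its symmetrized function. Every node picks one random point deep inside itself, and is \emph{certified} if its shape is on the list of that point. A convex function passes wherever it needs to. For an arbitrary function, double counting bounds the expected total size of the certified nodes.

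\smallskip\noindent
{\bf Finding the slope.} The values of $f$ are arbitrary reals, so no bound on precision is available when $x$ looks for its slope. However, the search depends on $p$ only through the signs of $O(\log n)$ affine functions of $p$. We run it on an unknown slope, and resolve each sign by a recursive call in one dimension less.

\subsection{Other Related Work}

Several of our tools come from optimization and convex geometry. The alternation between shrinking an ellipsoid and slicing it is that of Lenstra's integer programming algorithm~\cite{Len83}. Cutting with function values alone goes back to Nemirovski and Yudin~\cite{NY83}; see~\cite{CGM+19} for integer minimization with a comparison oracle. The symmetrized sublevel sets are discrete versions of Macbeath regions~\cite{Mac52}, whose packing properties underlie the economic cap covering theorem~\cite{ELR70,BL88}. Arya, da Fonseca and Mount~\cite{AFM17} built search graphs from Macbeath ellipsoids to answer membership queries for a known convex body. Our search for the slope is multidimensional parametric search~\cite{Meg79,NPT92,CM93}. What is new here is the certification rule, and the way these tools are combined so that they remain sound for a function that need not be convex.

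Convexity testing has also been studied in $L_p$ distance~\cite{BeRY14}, with parameterized bounds on the line~\cite{LNV22}, and for sets in place of functions~\cite{BMR19,BBH24}. Submodularity, the other classical second-order property, is studied in~\cite{PRR03,SV14,PY26}.

\paragraph{Note to the reader.} The geometric notation is set up in \S\ref{sec:ell}, and the search graph is built in \S\ref{sec:graph}. The certification theorem is in \S\ref{sec:cert}. The testers are in \S\ref{sec:test}, which uses only the statements of the earlier sections. The only outside results we need are Facts~\ref{fact:john} and~\ref{fact:flat}.

\section{Ellipsoids induced by a Domain}\label{sec:ell}

We fix the constants
\[
\lambda:=14d,\qquad\theta:=\frac{\lambda^{-d}}{8},\qquad\delta:=\frac{\theta}{8d},\qquad\delta':=\frac{\delta}{4\lambda},\qquad\kappa:=\frac{2\lambda d}{\theta}.
\]
Whenever a construction allows several choices, we make the choice by a fixed deterministic rule.

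A \emph{domain} is a nonempty lattice-convex subset of $[n]^d$. A \emph{flat} is the affine hull $\aff(W)$ of a set $W$ of at least two grid points. Every ellipsoid below is full-dimensional in some flat, and its volume is measured in that flat.

For an ellipsoid $E$, let $tE$ be its dilate by $t$ about its center, and let $\vec E$ be its translate centered at the origin. An \emph{$E$-ball of radius $t$} is a translate of $tE$ within the flat of $E$. By comparing difference bodies, if a translate of an ellipsoid $F$ lies in $E$ then $\vec F\subseteq\vec E$. Consequently,
\begin{equation}\label{eq:dilate}
F\subseteq E\quad\Longrightarrow\quad tF\subseteq(t+1)E\quad\text{for all }t>0.
\end{equation}
We say that $E$ is \emph{$t$-fine} if every $E$-ball of radius $t$ contains a point of $\Z^d$.

\begin{fact}[John~\cite{Joh48}]\label{fact:john}
If $J$ is the largest ellipsoid contained in a convex body $B$ of dimension at most $d$, then $B\subseteq dJ$.
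\end{fact}

\begin{fact}[Flatness theorem~\cite{Khi48,KL88}]\label{fact:flat}
Let $K$ be a convex body in a flat $A$, containing no point of $\Z^d$. There is a non-constant affine function on $A$ that is integral on $A\cap\Z^d$, and whose values on $K$ lie in an interval of length $O(1)$.
\end{fact}

\begin{claim}\label{clm:hull}
Let $K$ be an $E$-ball of radius $t$, and let $s\le t/2$. If every $E$-ball of radius $s$ inside $K$ meets a set $S$, then $\conv(S\cap K)$ contains the concentric $E$-ball of radius $t-2s$.
\end{claim}
\begin{proof}
Use coordinates in which $K$ is the Euclidean ball of radius $t$ about the origin. For any unit vector $u$, the ball of radius $s$ about $(t-s)u$ contains a point $z\in S\cap K$, and $\langle z,u\rangle\ge t-2s$.
\end{proof}

We now round ellipsoids to a fixed family. Call two ellipsoids $E,F$ \emph{close} if $\frac12E\subseteq F$ and $\frac12F\subseteq E$. For a set $W$ of at least two grid points, let $J(W)$ be the largest ellipsoid in $\conv(W)$. For each flat $A$, take the finitely many ellipsoids $J(W)$ with $\aff(W)=A$, and fix a maximal subfamily in which no two are close. Every $J(W)$ is close to some member $\hat J$ of this subfamily. Define $\el(W):=7d\,\hat J$. Ellipsoids of this form are called \emph{standard}.

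Two ellipsoids $E,F$ in the same flat are \emph{similar} if $\vec E\subseteq\kappa\vec F$ and $\vec F\subseteq\kappa\vec E$.

\begin{lemma}\label{lem:standard}
Standard ellipsoids have the following properties.
\begin{asparaenum}
\item {\em (Rounding.)} $\frac1\lambda\el(W)\subseteq J(W)\subseteq\conv(W)\subseteq d\,J(W)$, and $3d\,J(W)\subseteq\el(W)$.
\item {\em (Packing.)} For any ellipsoid $F$ and point $z$, only $O(1)$ standard ellipsoids contain $z$ and are similar to $F$.
\end{asparaenum}
\end{lemma}
\begin{proof}
We have $\frac1\lambda\el(W)=\frac12\hat J\subseteq J(W)$. Since $\frac12J(W)\subseteq\hat J$, \eqref{eq:dilate} gives $3d\,J(W)\subseteq(6d+1)\hat J\subseteq\el(W)$. The remaining inclusions follow from Fact~\ref{fact:john}.

For packing, note that closeness is invariant under affine maps. So we may assume that $z$ is the origin and $\vec F$ is the unit ball. The set of all ellipsoids $\hat J$ such that $7d\,\hat J$ contains $z$ and is similar to $F$ is then compact, and depends only on $d$ and the dimension of the flat. Each of its elements has a neighborhood in which any two ellipsoids are close. So $O(1)$ such neighborhoods cover the set, and each contains at most one member of the subfamily.
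\end{proof}

Given a function $g$, we order points by their $g$-values, break ties lexicographically, and denote this total order by $<_g$.

\begin{definition}[{\bf Caps}]
A \emph{cap} of $g$ on a domain $P$ is a nonempty initial segment of $P$ under $<_g$. An ellipsoid $E$ \emph{fits} a set $C$ if $\frac1\lambda E\subseteq\conv(C)\subseteq E$.
\end{definition}

By Lemma~\ref{lem:standard}, $\el(P)$ fits $P$, which is a cap of every function.

\begin{claim}\label{clm:order}
Let $g$ be convex on a finite set $S$.
\begin{asparaenum}
\item If $z\in S$ lies in the convex hull of $S'\subseteq S$, then $z\le_g w$ for some $w\in S'$. In particular, caps of a convex function are lattice-convex.
\item Every initial segment of $S$ has the form $\{y\in S:g(y)\le\ell(y)\}$ for an affine function $\ell$.
\end{asparaenum}
\end{claim}
\begin{proof}
For small enough $\xi>0$, the function $g(y)+\sum_i\xi^iy_i$ is injective on $S$ and induces the order $<_g$. It is convex on $S$, and it differs from $g$ by a linear function.
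\end{proof}

\section{Search Graphs and Convex Minimization}\label{sec:graph}

\subsection{Shrinking an Ellipsoid}

Let $P$ be a domain, and let $E$ be a $\delta$-fine ellipsoid in $\aff(P)$. Measure distances in the norm with unit ball $\vec E$. The set of \emph{probes} $Z(P,E)$ is a maximal subset of $P\cap4dE$ with pairwise distances greater than $\delta$. By a volume argument, $|Z(P,E)|=O(1)$. Moreover,
\begin{equation}\label{eq:net}
\text{every $E$-ball of radius $2\delta$ inside $\conv(P)\cap4dE$ contains a probe.}
\end{equation}
Indeed, there is an integer point within distance $\delta$ of the center of such a ball. This point lies in $P\cap4dE$, so there is a probe within distance $\delta$ of it.

\begin{shaded}
\noindent{\bf Shrink $(P,E,g)$}
\begin{asparaenum}
\item Read $g$ on $Z=Z(P,E)$. Fail if $g$ is not convex on $Z$.
\item Let $W$ be the shortest initial segment of $Z$ under $<_g$ whose convex hull contains an $E$-ball of radius $\theta$. Fail if there is none, or if $W\not\subseteq E$.
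\item Output $E'=\el(W)$.
\end{asparaenum}
\end{shaded}

\begin{lemma}\label{lem:shrink}
Let $g:P\to\R$ be any function on which \Shrink{} succeeds.
\begin{asparaenum}
\item {\em (Progress.)} $\vol(E')\le\vol(E)/2$ and $\frac\theta d\vec E\subseteq\vec{E'}$.
\item {\em (Safety.)} If $y\in P\setminus E'$ and $g$ is convex on $Z\cup\{y\}$, then $y>_gw$ for all $w\in W$.
\end{asparaenum}
\end{lemma}
\begin{proof}
Use coordinates in which $E$ is the unit ball. Let $B=\conv(W)$ and $J=J(W)$, so that $J\subseteq B\subseteq E$. Since $B\subseteq dJ$ contains a ball of radius $\theta$, we have $\frac\theta d\vec E\subseteq\vec J\subseteq\vec{E'}$.

We claim that $B$ contains no ball of radius $4\theta$. Otherwise it contains two disjoint balls of radius $3\theta/2$, and one of them, say $K$, avoids the last point of $W$. By Claim~\ref{clm:order}, all probes in $K$ belong to $W$. By~\eqref{eq:net} and Claim~\ref{clm:hull}, their convex hull contains a ball of radius $3\theta/2-4\delta\ge\theta$. This contradicts the minimality of $W$. Thus all semi-axes of $J$ are at most $1$, and one is less than $4\theta$. By Lemma~\ref{lem:standard},
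\[
\vol(E')\le\lambda^d\,\vol(J)\le4\theta\lambda^d\,\vol(E)=\vol(E)/2.
\]

For safety, let $o$ be the center of $J$, and let $t$ be the length of $y-o$ in the norm with unit ball $\vec J$. Since $3dJ\subseteq E'$, we have $t>3d$. Set $s=2d/t<2/3$, and consider
\[
K:=o+s(y-o)+\tfrac13\vec J\ \subseteq\ (1-s)J+sy\ \subseteq\ \conv(W\cup\{y\}).
\]
In the same norm, all points of $K$ are at distance between $2d-\frac13$ and $2d+\frac13$ from $o$. So $K$ is disjoint from $B\subseteq dJ$, and $K\subseteq3dJ\subseteq4dE$ by~\eqref{eq:dilate}. Also, $K$ contains an $E$-ball of radius $\theta/(3d)\ge2\delta$. By~\eqref{eq:net}, $K$ contains a probe $z$. Since $z\notin W$, it comes after every point of $W$. By Claim~\ref{clm:order}, it does not come after every point of $W\cup\{y\}$. Hence $y\ge_gz$.
\end{proof}

\begin{lemma}\label{lem:fit}
Suppose $g$ is convex on $P$, and $E$ is $\delta$-fine and fits a cap of $g$. Then \Shrink{} succeeds, and $E'$ fits a cap of $g$.
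\end{lemma}
\begin{proof}
Let $E$ fit the cap $C$. Since $C$ is lattice-convex, it contains all probes in $\frac1\lambda E$. By~\eqref{eq:net} and Claim~\ref{clm:hull}, the convex hull of these probes contains an $E$-ball of radius $1/\lambda-4\delta\ge\theta$. As $Z\cap C$ is an initial segment of $Z$, the set $W$ exists and $W\subseteq C\subseteq E$. So \Shrink{} succeeds.

Let $C'$ be the cap that ends at the last point of $W$. By safety, $C'\subseteq E'$. Furthermore, $\frac1\lambda E'\subseteq\conv(W)\subseteq\conv(C')$.
\end{proof}

\begin{claim}\label{clm:steps}
For any $g$, a sequence of successful \Shrink{} steps starting from $\el(P)$ has length $O(\log n)$.
\end{claim}
\begin{proof}
The first ellipsoid has volume $O(n^d)$, and each step at least halves the volume. The lattice translates of a $\delta$-fine ellipsoid cover its flat. So its volume is at least the covolume of a sublattice of $\Z^d$, which is at least $1$.
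\end{proof}

\subsection{The Search Graph}

The search graph does not depend on $f$. Each one-point domain is a node, called a \emph{leaf}. Its point is both its \emph{region} and its only probe. The other nodes are the pairs $(P,E)$, where $P$ is a domain with at least two points and $E$ is a standard ellipsoid in $\aff(P)$ with $\frac1\lambda E\subseteq\conv(P)$. The region of $(P,E)$ is $P\cap E$. The \emph{root} of a domain $P$ is the node $(P,\el(P))$, or the leaf $P$ if $|P|=1$. In both cases its region is $P$.

A node $(P,E)$ is \emph{fat} if $E$ is $\delta'$-fine, and \emph{thin} otherwise.
\begin{asparaitem}
\item A fat node has the probes $Z(P,E)$. Its children are the nodes $(P,\el(W))$, over all $W\subseteq Z(P,E)\cap E$ with $\aff(W)=\aff(P)$.
\item A thin node has no probes. Some translate of $\delta'E$ contains no integer point. So by Fact~\ref{fact:flat}, $P\cap E$ is covered by $O(1)$ parallel hyperplanes of $\aff(P)$. They partition $P\cap E$ into domains of smaller dimension, called \emph{slices}. The children of the node are the roots of its slices.
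\end{asparaitem}
Every node has $O(1)$ children.

\begin{definition}[{\bf Runs}]
The \emph{run} of a slope $p$ from a domain $P_0$ starts at the root of $P_0$. From a fat node $(P,E)$ it moves to the child given by \Shrink$(P,E,g_p)$. From a thin node it moves to all children. The run stops and \emph{fails} if a call to \Shrink{} fails.
\end{definition}

\begin{lemma}\label{lem:run}
For any $f$, a run has $O(\log n)$ nodes. If $f$ is convex, then the run of $p$ does not fail, and for each of its nodes $(P,E)$, the ellipsoid $E$ fits a cap of $g_p$ on $P$.
\end{lemma}
\begin{proof}
In each domain, the run visits $O(\log n)$ fat nodes by Claim~\ref{clm:steps}, and at most one thin node. A thin node leads to $O(1)$ domains of smaller dimension, so the run meets $O(1)$ domains in all. The second statement holds at roots, and Lemma~\ref{lem:fit} preserves it.
\end{proof}

\section{The Certification Theorem}\label{sec:cert}

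Let $P$ be a domain and $z\in P$. Define the symmetrized domain and function
\[
P_z:=P\cap(2z-P),\qquad f_z(y):=f(y)+f(2z-y).
\]
The \emph{list} of $z$ in $P$ is a sequence of ellipsoids. It is empty unless $\aff(P_z)=\aff(P)$ and $|P|\ge2$. Otherwise, it starts with $F_0=\el(P_z)$. As long as $F_i$ is $\delta$-fine and \Shrink$(P_z,F_i,f_z)$ succeeds, the output is the next entry $F_{i+1}$. The list depends only on $P$, $z$ and $f$. By Claim~\ref{clm:steps}, it has $O(\log n)$ entries and is computed with $O(\log n)$ queries to $f$.

The \emph{core} of a fat node is $\core(P,E):=\Z^d\cap\frac1{2\lambda}E$. It is a nonempty subset of $P$. Every fat node independently draws a uniformly random point of its core, called its \emph{anchor}.

\begin{definition}[{\bf Certified and live nodes}]
A fat node $(P,E)$ is \emph{certified} if $E$ is similar to some ellipsoid in the list of its anchor in $P$. Given a starting domain $P_0$, a node is \emph{live} if it can be reached from the root of $P_0$ by a path on which every fat node, except possibly the last, is certified.
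\end{definition}

\begin{theorem}[Certification]\label{thm:cert}
Fix a starting domain $P_0$.
\begin{asparaenum}
\item If $f$ is convex, then for every choice of anchors, all fat nodes of all runs are certified.
\item For any function $f$, the expected sum of the sizes of the regions of the live nodes is $O(|P_0|\log^dn)$.
\end{asparaenum}
\end{theorem}

We first prove the second part, which is a counting argument. The first part is proved in \S\ref{sec:match}.

\begin{claim}\label{clm:core}
For a fat node $(P,E)$, the regions of its children have total size $O(|\core(P,E)|)$.
\end{claim}
\begin{proof}
A child $(P,E')$ has $\frac1\lambda E'\subseteq E$, so $E'\subseteq(\lambda+1)E$ by~\eqref{eq:dilate}. Cover $(\lambda+1)E$ by $O(1)$ many $E$-balls of radius $1/(8\lambda)$. Since $E$ is $\delta'$-fine, there is an integer point $z_0\in\frac1{4\lambda}E$. If a ball of the cover contains an integer point $a$, then $y\mapsto y-a+z_0$ maps its integer points injectively into the core. Finally, there are only $O(1)$ children.
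\end{proof}

\begin{lemma}\label{lem:count}
For any $f$ and any domain $P$, the expectation of $\sum|\core(P,E)|$, summed over all certified nodes $(P,E)$, is $O(|P|\log n)$.
\end{lemma}
\begin{proof}
The anchor is uniform in the core. So the expectation equals the number of pairs $(E,z)$ such that $(P,E)$ is fat, $z\in\core(P,E)$, and $E$ is similar to an entry of the list of $z$. There are $|P|$ choices of $z$, and each list has $O(\log n)$ entries. By the packing property in Lemma~\ref{lem:standard}, each entry accounts for $O(1)$ ellipsoids $E$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cert}, part 2]
Call a domain live if it is $P_0$ or a slice of a live thin node. Every live node belongs to a live domain. Let $a_r$ be the expected total size of the live domains of dimension $r$, and let $b_r$ be the expected total size of the regions of their live nodes.

A live node with domain $P$ is the root of $P$, or a child of a certified node with domain $P$. Whether $P$ is live depends only on the anchors in domains of larger dimension, and these are independent of the anchors in $P$. So Claim~\ref{clm:core} and Lemma~\ref{lem:count} give $b_r=O(\log n)\cdot a_r$ for $r\ge1$. Clearly $b_0=a_0$.

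The slices of a thin node partition its region, so $a_r\le|P_0|+\sum_{r'>r}b_{r'}$. By downward induction, $a_r=O(|P_0|\log^{d-r}n)$. Therefore $\sum_rb_r=O(|P_0|\log^dn)$.
\end{proof}

\subsection{Convexity implies certification}\label{sec:match}

Part 1 of Theorem~\ref{thm:cert} follows from Lemma~\ref{lem:run} and the next lemma.

\begin{lemma}\label{lem:match}
Let $f$ be convex, and let $(P,E)$ be a fat node such that $E$ fits a cap of some $g_p$ on $P$. Then for every $z\in\core(P,E)$, the list of $z$ contains an ellipsoid similar to $E$.
\end{lemma}
\begin{proof}
Let $E$ fit the cap $C$. By Claim~\ref{clm:order}, $C=\{y\in P:f(y)\le\ell(y)\}$ for an affine function $\ell$. Define
\[
U:=\{y\in P_z:f_z(y)\le2\ell(z)\}.
\]
Since $\ell(y)+\ell(2z-y)=2\ell(z)$, we have
\begin{equation}\label{eq:macbeath}
C\cap(2z-C)\ \subseteq\ U\ \subseteq\ C\cup(2z-C).
\end{equation}
The set $z+\frac1{2\lambda}\vec E$ is symmetric about $z$, and lies in $\frac1\lambda E\subseteq\conv(C)$. So its integer points lie in $C\cap(2z-C)$. Since $E$ is $\delta'$-fine, Claim~\ref{clm:hull} applies to these points with $s=\delta'$. On the other side, both $C$ and $2z-C$ lie in $2E$. Thus~\eqref{eq:macbeath} gives
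\begin{equation}\label{eq:sandwich}
z+\tfrac1{4\lambda}\vec E\ \subseteq\ \conv(U)\ \subseteq\ 2E.
\end{equation}
In particular $\aff(P_z)=\aff(P)$, so the list $F_0,F_1,\ldots$ is nonempty.

The function $f_z$ is convex on $P_z$, and $U$ is one of its caps. By Lemma~\ref{lem:fit}, each $F_i$ fits a cap $C_i$ of $f_z$, where $C_0=P_z$. Let $i$ be the last index with $C_i\supseteq U$. Then $F_i\supseteq\conv(U)$, and~\eqref{eq:sandwich} gives
\[
\vec E\subseteq4\lambda\vec F_i.
\]
Since $\delta=4\lambda\delta'$, it follows that $F_i$ is $\delta$-fine. By Lemma~\ref{lem:fit}, the list has a next entry $F_{i+1}$. The caps of $f_z$ are nested, so $C_{i+1}\subseteq U$ by the choice of $i$. Hence $\frac1\lambda F_{i+1}\subseteq2E$. By the progress property in Lemma~\ref{lem:shrink},
\[
\vec F_i\ \subseteq\ \tfrac d\theta\vec F_{i+1}\ \subseteq\ \tfrac{2\lambda d}{\theta}\vec E=\kappa\vec E.
\]
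As $4\lambda\le\kappa$, the ellipsoids $F_i$ and $E$ are similar.
\end{proof}

\section{Search Graphs and Convexity Testing}\label{sec:test}

\subsection{Testers for the Uniform Distribution}\label{sec:unif}

In this subsection, runs and live nodes are taken from $P_0=[n]^d$. We need two procedures. The first lets a point meet every live node that could discard it.

\begin{shaded}
\noindent{\bf Sweep $(y)$}
\begin{asparaenum}
\item Query $f(y)$. Explore the search graph from the root of $P_0$, processing each node at most once.
\item At a thin node, go on to the child whose region contains $y$.
\item At a fat node, query its probes and decide whether it is certified. If it is, go on to all children whose regions contain $y$.
\end{asparaenum}
\end{shaded}

\begin{claim}\label{clm:sweep}
For any $f$ and a uniformly random $y\in P_0$, \Sweep$(y)$ makes $O(\log^{d+1}n)$ queries in expectation over $y$ and the anchors.
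\end{claim}
\begin{proof}
Every node it visits is live and has $y$ in its region. By Theorem~\ref{thm:cert}, the expected number of such nodes is $O(\log^dn)$. Each costs $O(\log n)$ queries.
\end{proof}

The second procedure looks for a slope that supports $f$ at a given point $x$. It begins by querying $f(x)$. At all times, let $\Pi$ be the set of slopes $p$ such that $g_p(z)\ge g_p(x)$ for every point $z$ that the procedure has queried so far. This set is convex and can only shrink. It is shared by all recursive calls. The argument $L$ below is an affine subspace of the space of slopes.

\begin{shaded}
\noindent{\bf Search $(x,L)$}

\noindent Simulate, one node at a time, the run of an unspecified slope in $L\cap\Pi$. Return \textsc{none} as soon as $L\cap\Pi$ is empty.
\begin{asparaenum}
\item On reaching a node, query its probes.
\item At a fat node, choose a sign for $\phi(p)=g_p(z)-g_p(z')$ for each pair of probes $z,z'$, as follows.
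\begin{compactitem}
\item If $\phi$ is constant on $L$, use the sign of that constant (possibly zero).
\item Otherwise, call \Search$(x,L\cap\{\phi=0\})$. If it returns a slope, return that slope. If it returns \textsc{none}, use the sign that $\phi$ has on $L\cap\Pi$.
\end{compactitem}
\item The signs determine the order of the probes, and hence the outcome of \Shrink. If \Shrink{} fails, abort all calls.
\item When the run is complete, return a slope in $L\cap\Pi$.
\end{asparaenum}
\end{shaded}

\begin{lemma}\label{lem:search}
For any $f$, \Search$(x,\R^d)$ makes $O(\log^{d+1}n)$ queries. If it returns a slope $p$, then the run of $p$ does not fail, and $g_p(z)\ge g_p(x)$ for all probes $z$ of that run. If $f$ is convex, it returns a slope.
\end{lemma}
\begin{proof}
A call returns \textsc{none} only when $L\cap\Pi$ is empty. So if the recursive call in Step 2 returns \textsc{none}, then $\phi$ has no zero on the convex set $L\cap\Pi$, and its sign there is well defined. As $\Pi$ only shrinks, the following invariant holds: every slope in $L\cap\Pi$ has all the signs chosen so far, and its run begins with the nodes simulated so far.

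By the invariant, a slope returned in Step 4 has the simulated run. All probes of this run have been queried, and the slope lies in $\Pi$. This proves the second statement. If $f$ is convex, no run fails, by Lemma~\ref{lem:run}, and $\Pi$ always contains a subgradient at $x$. This proves the third.

By the invariant and Lemma~\ref{lem:run}, one call simulates $O(\log n)$ nodes. So it makes $O(\log n)$ queries of its own, and $O(\log n)$ recursive calls on subspaces of one dimension less. A call with $\dim L=0$ makes no recursive calls. The total is $O(\log^{d+1}n)$.
\end{proof}

\begin{shaded}
\noindent{\bf Inspect $(x)$}
\begin{asparaenum}
\item Run \Sweep$(x)$.
\item Run \Search$(x,\R^d)$. If it returns a slope, decide for each fat node in the run of that slope whether the node is certified.
\end{asparaenum}
\end{shaded}

The certifications in Step 2 cost $O(\log^2n)$ queries. Once the anchors are fixed, \Inspect{} is deterministic. Let $Q(x)$ be the set of points it queries, and call $x$ \emph{good} if $f$ is convex on $Q(x)$.

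\begin{lemma}\label{lem:good}
For any $f$ and any choice of anchors, $f$ is convex on the set of good points.
\end{lemma}
\begin{proof}
Let $x$ be good, and let $h$ be a convex function that agrees with $f$ on $Q(x)$. Then \Inspect$(x)$ behaves identically on $f$ and on $h$. Apply Lemma~\ref{lem:search} and Theorem~\ref{thm:cert} to $h$: the search returns a slope $p$, and all fat nodes of its run are found to be certified. Both statements therefore hold for $f$ as well. From now on we refer only to $f$.

By~\eqref{eq:support}, it suffices to show that $g_p(y)\ge g_p(x)$ for every good $y$. Consider the nodes of the run of $p$ that are visited by \Sweep$(y)$. The root is one of them. Among them, take a node $v$ that is as deep in the run as possible. Its region contains $y$.

The node $v$ is not thin, for then both the run and the sweep would go on to the slice containing $y$. If $v$ is a leaf, then $y$ is a probe of the run, and Lemma~\ref{lem:search} gives $g_p(y)\ge g_p(x)$.

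Finally, let $v=(P,E)$ be fat, and let $E'=\el(W)$ be the output of \Shrink$(P,E,g_p)$. Since $v$ is certified, the sweep would visit $(P,E')$ if $y\in E'$. Hence $y\in P\setminus E'$. The sweep has queried $Z(P,E)\cup\{y\}$, and $y$ is good, so $g_p$ is convex on this set. By the safety property in Lemma~\ref{lem:shrink}, $g_p(y)\ge g_p(w)$ for $w\in W$. As $w$ is a probe of the run, $g_p(w)\ge g_p(x)$.
\end{proof}

\begin{shaded}
\noindent{\bf Convexity Tester}
\begin{asparaenum}
\item Draw the anchors. (Each can be drawn when it is first needed.)
\item Sample $\lceil8/\eps\rceil$ independent points $x\sim\cD$, and run \Inspect$(x)$ on each. Stop early if the number of queries would exceed the budget.
\item Reject if and only if $f$ is not convex on the set of queried points.
\end{asparaenum}
\end{shaded}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The tester never rejects a convex function. By Claim~\ref{clm:sweep} and Lemma~\ref{lem:search}, for every $f$ the expected number of queries without a budget is at most some $q=O(\eps^{-1}\log^{d+1}n)$. Set the budget to $10q$. By Markov's inequality, the tester stops early with probability at most $1/10$.

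Suppose $f$ is $\eps$-far from convex. By Lemma~\ref{lem:good}, for every choice of anchors, some convex function agrees with $f$ on all good points. So the points that are not good have mass at least $\eps$. One of them is sampled with probability at least $1-e^{-8}$. The tester then rejects unless it stops early, and $1-e^{-8}-1/10>2/3$.
\end{proof}

\subsection{Testers for Non-Uniform Distributions}

The proof above averages over the domain only in Claim~\ref{clm:sweep}. The cost of \Search{} is a worst-case bound, and it does not require $x$ to lie in the domain being searched. This lets us use several starting domains at once.

\begin{proof}[Proof of Theorem~\ref{thm:tame}]
Let $P_1,\ldots,P_m$ be as in Definition~\ref{def:tame}, with empty sets discarded. Call $y$ \emph{covered} if it lies in some $P_i$ with $\cD(y)\le m/|P_i|$, and fix such an index $i(y)$. We make three changes to the tester.
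\begin{compactitem}
\item Sampled points that are not covered are ignored.
\item \Sweep$(y)$ starts at the root of $P_{i(y)}$.
\item The run of a slope consists of its runs from $P_1,\ldots,P_m$, one after another.
\end{compactitem}
A run now has $O(m\log n)$ nodes. The proof of Lemma~\ref{lem:search} gives $O((m\log n)^{d+1})$ queries for \Search, and certifying the final run costs $O(m\log^2n)$. Applying Claim~\ref{clm:sweep} with $P_0=P_i$, the expected cost of a sweep is at most
\[
\sum_{i}\frac{m}{|P_i|}\cdot O(|P_i|\log^{d+1}n)=O(m^2\log^{d+1}n).
\]
The proof of Lemma~\ref{lem:good}, applied to the run from $P_{i(y)}$, shows that $f$ is convex on the set of good covered points. So if $f$ is $\eps$-far, the covered points that are not good have mass at least $\eps/2$. With a budget of ten times the bound on the expected cost, the tester rejects with probability at least $1-e^{-4}-1/10>2/3$.
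\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dist}]
Suppose the mass function of $\cD$ is the restriction of a log-concave function. Then the sets $P_i=\{y:\cD(y)\ge2^{-i}\}$ are lattice-convex, and $|P_i|\le2^i$. Take $1\le i\le\lceil\log_2(2n^d/\eps)\rceil$. The points outside these sets have total mass at most $\eps/2$. If $P_i$ is the first set that contains $y$, then $\cD(y)\le2^{1-i}\le2/|P_i|$. So $\cD$ is $(m,\eps)$-tame with $m=O(\log(n/\eps))$.

For a product distribution, apply the same construction to each marginal, with $1\le i\le\lceil\log_2(2dn/\eps)\rceil$. If a marginal has at most $k$ modes, each of its sets is a union of at most $k$ intervals. Take all boxes that are products of such intervals. Outside a set of mass $\eps/2$, every point $y$ lies in a box $P$ with $\cD(y)\le2^d/|P|$. So $\cD$ is $(m,\eps)$-tame with $m=O((k\log(n/\eps))^d)$. In both cases Theorem~\ref{thm:tame} applies.
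\end{proof}

{\small
\begin{thebibliography}{CGM{\etalchar{+}}19}
\providecommand{\etalchar}[1]{$^{#1}$}

\bibitem[AFM17]{AFM17} S.~Arya, G.~D. da~Fonseca, and D.~M. Mount. Optimal approximate polytope membership. In \emph{SODA}, 2017.

\bibitem[BBB20]{BBB20} A.~Belovs, E.~Blais, and A.~Bommireddi. Testing convexity of functions over finite domains. In \emph{SODA}, 2020.

\bibitem[BBH24]{BBH24} H.~Black, E.~Blais, and N.~Harms. Testing and learning convex sets in the ternary hypercube. In \emph{ITCS}, 2024.

\bibitem[Ben19]{Ben19} O.~Ben-Eliezer. Testing local properties of arrays. In \emph{ITCS}, 2019.

\bibitem[BeRY14]{BeRY14} P.~Berman, S.~Raskhodnikova, and G.~Yaroslavtsev. $L_p$-testing. In \emph{STOC}, 2014.

\bibitem[BL88]{BL88} I.~B\'ar\'any and D.~G. Larman. Convex bodies, economic cap coverings, random polytopes. \emph{Mathematika}, 35, 1988.

\bibitem[BMR19]{BMR19} P.~Berman, M.~Murzabulatov, and S.~Raskhodnikova. Testing convexity of figures under the uniform distribution. \emph{Random Structures \& Algorithms}, 54, 2019.

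\bibitem[BRY14]{BRY14} E.~Blais, S.~Raskhodnikova, and G.~Yaroslavtsev. Lower bounds for testing properties of functions over hypergrid domains. In \emph{CCC}, 2014.

\bibitem[CDJS14]{CDJS14} D.~Chakrabarty, K.~Dixit, M.~Jha, and C.~Seshadhri. Property testing on product distributions: Optimal testers for bounded derivative properties. arXiv, April 2014.

\bibitem[CGM$^+$19]{CGM+19} A.~Yu. Chirkov, D.~V. Gribanov, D.~S. Malyshev, P.~M. Pardalos, S.~I. Veselov, and N.~Yu. Zolotykh. On the complexity of quasiconvex integer minimization problem. \emph{Journal of Global Optimization}, 73, 2019.

\bibitem[CM93]{CM93} E.~Cohen and N.~Megiddo. Maximizing concave functions in fixed dimension. In \emph{Complexity in Numerical Optimization}. World Scientific, 1993.

\bibitem[EKK$^+$00]{EKK+00} F.~Erg\"un, S.~Kannan, R.~Kumar, R.~Rubinfeld, and M.~Viswanathan. Spot-checkers. \emph{Journal of Computer and System Sciences}, 60, 2000.

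\bibitem[ELR70]{ELR70} G.~Ewald, D.~G. Larman, and C.~A. Rogers. The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space. \emph{Mathematika}, 17, 1970.

\bibitem[Joh48]{Joh48} F.~John. Extremum problems with inequalities as subsidiary conditions. In \emph{Studies and Essays Presented to R.~Courant}. Interscience, 1948.

\bibitem[Khi48]{Khi48} A.~Ya. Khinchine. A quantitative formulation of Kronecker's theory of approximation. \emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 12, 1948.

\bibitem[KL88]{KL88} R.~Kannan and L.~Lov\'asz. Covering minima and lattice-point-free convex bodies. \emph{Annals of Mathematics}, 128, 1988.

\bibitem[Len83]{Len83} H.~W. Lenstra, Jr. Integer programming with a fixed number of variables. \emph{Mathematics of Operations Research}, 8, 1983.

\bibitem[LNV22]{LNV22} A.~Lahiri, I.~Newman, and N.~Varma. Parameterized convexity testing. In \emph{SOSA}, 2022.

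\bibitem[Mac52]{Mac52} A.~M. Macbeath. A theorem on non-homogeneous lattices. \emph{Annals of Mathematics}, 56, 1952.

\bibitem[Meg79]{Meg79} N.~Megiddo. Combinatorial optimization with rational objective functions. \emph{Mathematics of Operations Research}, 4, 1979.

\bibitem[NPT92]{NPT92} C.~H. Norton, S.~A. Plotkin, and \'E.~Tardos. Using separation algorithms in fixed dimension. \emph{Journal of Algorithms}, 13, 1992.

\bibitem[NY83]{NY83} A.~S. Nemirovski and D.~B. Yudin. \emph{Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.

\bibitem[PRR03]{PRR03} M.~Parnas, D.~Ron, and R.~Rubinfeld. On testing convexity and submodularity. \emph{SIAM Journal on Computing}, 32, 2003.

\bibitem[PY26]{PY26} D.~Palit and Y.~Yoshida. Submodularity is barely testable. arXiv:2611.02374, 2026.

\bibitem[SV14]{SV14} C.~Seshadhri and J.~Vondr\'ak. Is submodularity testable? \emph{Algorithmica}, 69, 2014.

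\end{thebibliography}
}
\end{document}
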